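\documentclass[a4paper]{amsart}

\usepackage{amsthm, amssymb, amsmath, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ov}{\overline}
\newcommand{\td}{\tilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dr}{\mathfrak{d}}
\newcommand{\ms}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\def\d{{\mathrm{d}}}
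\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\sym}{sym}

\title[Variance decay and long-time tails for asymmetric exclusion]{Variance decay and long-time tails for the asymmetric exclusion process in dimension $d \ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For the asymmetric exclusion process on $\Z^d$, $d \ge 3$, with any irreducible finite-range jump law and at any density, we show that local functions relax to equilibrium as $t^{-d/2}$ in the variance sense, and we identify the constant. A local limit theorem for the second class particle follows. We also prove that the autocorrelation of the total current has the $t^{-d/2}$ tail predicted by van Beijeren, Kutner and Spohn, with the amplitude given by mode-coupling theory. The method rests on a Nash inequality in which spatial averages play the role of the $L^1$ norm, combined with a quantitative comparison with independent particles.

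\bigskip
\noindent \textsc{R\'esum\'e.} Pour le processus d'exclusion asym\'etrique sur $\Z^d$, $d \ge 3$, nous montrons que la variance des fonctions locales d\'ecro\^it comme $t^{-d/2}$, et nous identifions la constante. Il en d\'ecoule un th\'eor\`eme limite local pour la particule de seconde classe. Nous \'etablissons aussi l'asymptotique de l'autocorr\'elation du courant total pr\'edite par la th\'eorie du couplage de modes.
\end{abstract}
\maketitle

\section{Introduction}

In a system with a conservation law, a local excess of the conserved quantity can only disappear by spreading out, so that the return to equilibrium is algebraic. It was found in \cite{aw} that currents also have slowly decaying correlations, although they are not conserved. Mode-coupling theory \cite{ehl} explains these \emph{long-time tails} by the overlap of the current with products of two conserved modes. For a lattice gas driven by an external field, van Beijeren, Kutner and Spohn \cite{bks} predicted in this way a superdiffusive behaviour in dimensions $1$ and $2$. For $d \ge 3$, they predicted a Gaussian spreading of density correlations, together with a tail of order $t^{-d/2}$ for the correlations of the total current (see also \cite{spohn}).

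For reversible dynamics, algebraic relaxation has been established in many cases. The symmetric exclusion process is treated in \cite{bz} by a Nash inequality, in the spirit of \cite{ligg2}. The exact asymptotics of the variance are obtained in \cite{jlqy} for symmetric zero-range processes, and in \cite{gy} for non-gradient exclusion processes that are reversible with respect to a product measure. For mixing Gibbs measures, \cite{ccr} gives the exponent up to an arbitrarily small loss.

The simplest driven model is the asymmetric exclusion process. Its superdiffusivity in low dimension is by now well understood, see \cite{lqsy,bs} for $d = 1$ and \cite{yau,moulard} for $d = 2$. When $d \ge 3$, the works \cite{emy,ly,loy,lov} construct a finite diffusion matrix, and \cite{clo} shows that the density fluctuations converge to an Ornstein--Uhlenbeck process (see \cite{cgt} for the stochastic Burgers equation). These results for $d \ge 3$ concern Laplace transforms in time, or averages in space over the diffusive scale. To our knowledge, the order of decay of the variance, the pointwise behaviour of the two-point function and the long-time tail have all remained open. The purpose of this paper is to settle these three questions.

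Here is the model. Throughout, $d \ge 3$. Let $p : \Z^d \to [0,+\infty)$ satisfy $p(0) = 0$ and $p(z) = 0$ for $|z| > r$, where $r$ is an integer, and assume that the support of $p$ generates the group $\Z^d$. The exclusion process $(\eta(t))_{t \ge 0}$ is the Markov process on $\{0,1\}^{\Z^d}$ with generator
$$
\L f(\eta) = \sum_{x,y \in \Z^d} p(y-x) \, \eta_x (1-\eta_y) \, \nabla_{xy} f(\eta), \qquad \nabla_{xy} f(\eta) = f(\eta^{xy}) - f(\eta),
$$
where $\eta^{xy}$ is obtained from $\eta$ by exchanging $\eta_x$ and $\eta_y$. We write $P_t$ for its semi-group. We fix $\rho \in (0,1)$, and start the process from the Bernoulli product measure $\nu_\rho$, which is invariant. A function is \emph{local} if it depends on finitely many coordinates. Our first goal is to show that, for such a function,
\begin{equation}
\label{obj}
\var(P_t f) \le C t^{-d/2}.
\end{equation}

One may try to compare the resolvent of $\L$ with that of its symmetric part. This does bound the Laplace transform of $\cov(f,P_t f)$. In the absence of reversibility, however, this covariance is not the variance of $P_{t/2} f$ and need not be monotone, so that no estimate at a fixed time results.

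We rely instead on an idea introduced by Mourrat \cite{mourrat} for the environment viewed by a random walk. Let $(\theta_x f)(\eta) = f(\eta_{x + \cdot})$, $\Lambda_R = \{-R,\ldots,R\}^d$, and
\begin{equation}
\label{defN}
S_R f = \sum_{x \in \Lambda_R} \theta_x f, \qquad \cN(f) = \sup_{R \ge 0} \frac{1}{|\Lambda_R|} \int (S_R f)^2 \, \d \nu_\rho .
\end{equation}
If the Dirichlet form controls $\theta_x f - f$, then $f$ is close to its spatial averages, and one obtains a Nash inequality involving $\cN$. Moreover, $\cN$ decreases along any contraction semi-group that commutes with translations. Neither step uses reversibility.

In \cite{mourrat}, translations are the elementary moves of the dynamics. Here, a translation displaces infinitely many particles. It can nevertheless be performed with $n$ exchanges on a monomial of degree $n$. The idea thus applies to the dynamics truncated at degree $N$, at the price of a power of $N$. Since the truncation error decays faster than any power of $N$, one can let $N$ be a small power of $t$, and obtain (\ref{obj}) up to an arbitrarily small loss in the exponent.

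To remove this loss and find the constant, we compare the truncated semi-group with that of independent particles. The rate is polynomial in $t$, with an exponent that does not depend on $N$. Iterating this comparison over dyadic times then yields the long-time tail.

Several other ingredients are borrowed. The decomposition by degree and the estimates of section~\ref{s:degree} are variants of those of \cite{ly,svy}, see also \cite{klo}. The combination of spatial averaging with a two-scale expansion in each degree is used in the reversible setting by Gu and Yang \cite{gy}, following \cite{jlqy}; theirs is the closest earlier work. The weighted estimate follows the method of Davies \cite{davies}, and the iteration over scales goes back to \cite{al}.

\section{Statement of the main results}
\label{s:statement}

Let $\chi = \rho(1-\rho)$, $\dr = \sum_z z \, p(z)$ and $v = (1-2\rho)\dr$. For a local function $f$, we define the polynomial $\td f(\rho) = \int f \, \d \nu_\rho$. Its derivatives $\td f'$, $\td f''$ are always evaluated at $\rho$. The current in direction $i$ and the total current correlations are
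$$
W_i = \sum_z z_i \, p(z) \, \eta_0(1-\eta_z), \qquad \Gamma_{ij}(t) = \sum_{x \in \Z^d} \cov(W_i, \theta_x P_t W_j) - \chi v_i v_j .
$$
Writing $\sym$ for the symmetric part of a matrix, the diffusion matrix is given by the Green--Kubo formula
\begin{equation}
\label{GK}
D = D_1 + \frac{1}{\chi} \lim_{\mu \to 0} \int_0^{+\infty} e^{-\mu t} \sym \Gamma(t) \, \d t, \qquad D_1 = \frac12 \sum_z p(z) \, z z^T .
\end{equation}
The limit exists and $D \ge D_1 > 0$, as we will recover in section~\ref{s:corr}. We write $G_t$ for the Gaussian density on $\R^d$ with mean $vt$ and covariance $2Dt$, and let
$$
\kappa = (8\pi)^{-d/2} (\det D)^{-1/2}.
$$
In the statements below, $\delta > 0$ depends only on $p$ and $\rho$.

We begin with the decay of the variance.

\begin{thm}
\label{main:var}
For any local function $f$, there exists $C > 0$ such that for any $t \ge 1$,
$$
\Big\| P_t f - \td f(\rho) - \td f' \sum_{x \in \Z^d} G_t(-x) (\eta_x - \rho) \Big\|_{L^2(\nu_\rho)} \le C t^{-d/4-\delta}.
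$$
In particular, $\var(P_t f) = \chi \, (\td f')^2 \, \kappa \, t^{-d/2} + O(t^{-d/2-\delta})$.
\end{thm}

Let $Q_t$ be the position of a second class particle started from the origin, the other sites being distributed according to $\nu_\rho$. By the basic coupling, $\cov(\eta_0(0),\eta_x(t)) = \chi \, \P[Q_t = x]$.

\begin{thm}
\label{main:llt}
For any local functions $f$ and $g$, there exists $C > 0$ such that for any $t \ge 1$,
$$
\sup_{x \in \Z^d} \big| \cov(g, \theta_x P_t f) - \chi \, \td f' \, \td g' \, G_t(x) \big| \le C t^{-d/2-\delta}.
$$
In particular, $\sup_x |\P[Q_t = x] - G_t(x)| \le C t^{-d/2-\delta}$.
\end{thm}

When these correlations are summed over $x$, the Gaussian term becomes a constant. The long-time tail is the next term, and it is not a consequence of Theorem~\ref{main:llt}.

\begin{thm}
\label{main:tail}
For any local functions $f$ and $g$, as $t$ tends to infinity,
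$$
\sum_{x \in \Z^d} \cov(g, \theta_x P_t f) = \chi \, \td f' \, \td g' + \frac{\chi^2}{2} \, \td f'' \, \td g'' \, \kappa \, t^{-d/2} + O(t^{-d/2-\delta}).
$$
\end{thm}

Applied to the current, this gives the prediction of \cite{bks}. It also gives the speed at which the mean square displacement of the second class particle becomes diffusive.

\begin{cor}
\label{main:cor}
As $t$ tends to infinity,
$$
\Gamma(t) = 2 \chi^2 \kappa \, \dr \dr^T \, t^{-d/2} + O(t^{-d/2-\delta}).
$$
The integral in (\ref{GK}) thus converges absolutely for $\mu = 0$, and the covariance matrix of $Q_t$ satisfies
$$
2Dt - \cov(Q_t) =
\left|
\begin{array}{ll}
16 \chi \kappa \, \dr \dr^T \sqrt{t} + o(\sqrt{t}) & \text{if } d = 3, \\
4 \chi \kappa \, \dr \dr^T \ln(t) + O(1) & \text{if } d = 4, \\
O(1) & \text{if } d \ge 5.
\end{array}
\right.
$$
\end{cor}

\noindent \textbf{Remarks.} No smallness of the asymmetry is required. When $\dr \neq 0$, the restriction to $d \ge 3$ cannot be removed, because of the superdiffusivity recalled above. We have not tried to optimize $\delta$.

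The truncated dynamics is introduced in section~\ref{s:degree}, and its Nash inequality is proved in section~\ref{s:nash}. Section~\ref{s:weight} contains a weighted estimate, from which we build approximate correctors in section~\ref{s:corr}. These serve in section~\ref{s:comp} for the comparison with independent particles. Theorems~\ref{main:var} and \ref{main:llt} are proved in section~\ref{s:var}, and Theorem~\ref{main:tail} and its corollary in section~\ref{s:tail}.

\noindent \textbf{Further notation.} We write $\la \cdot,\cdot \ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\nu_\rho)$, $|\cdot|$ for the Euclidean norm or the cardinality, and $(e_j)$ for the canonical basis. Let
$$
b(z) = \frac{p(z)+p(-z)}{2}, \qquad a(z) = \frac{p(z)-p(-z)}{2},
$$
so that $|a| \le b$. The Dirichlet form is
$$
\cE(u) = -\la u, \L u \ra = \frac14 \sum_{x,y} b(y-x) \|\nabla_{xy} u\|^2 .
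$$
Constants $c, C > 0$ may change from line to line. They may depend on $p$, $\rho$ and on the local functions and exponents under consideration, but never on $t$ or on the truncation level $N$. We write
$$
X \lesssim Y \qquad \text{for} \qquad X \le C N^K Y,
$$
where $K$ is such a constant which, in addition, does not depend on the local functions. The level $N$ is always assumed to exceed a suitable constant.

\section{Reduction to bounded degree}
\label{s:degree}

Let $\xi_x = (\eta_x - \rho)/\sqrt{\chi}$. The products $\xi_B = \prod_{x \in B} \xi_x$, for finite $B \subseteq \Z^d$, form an orthonormal basis. We identify $u = \sum_B u(B) \xi_B$ with its \emph{kernel} $(u(B))_B$. The component $u_n$ of \emph{degree} $n$ is the restriction of the kernel to sets of cardinality $n$. We write $B^{xy}$ for the image of $B$ under the transposition of $x$ and $y$.

The adjoint of $\L$ is obtained by changing $a$ into $-a$. From $\xi_x^2 = 1 + (1-2\rho)\chi^{-1/2} \xi_x$, one gets the classical decomposition $\L = \cS + \cA_0 + \cA_+ + \cA_-$ (see \cite{klo}), where
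\begin{align}
\cS u(B) & = \sum_{x \in B, \, y \notin B} b(y-x) \big(u(B^{xy}) - u(B)\big), \notag \\
\cA_0 u(B) & = (1-2\rho) \sum_{x \in B, \, y \notin B} a(y-x) \big(u(B^{xy}) - u(B)\big), \notag \\
\cA_+ u(B) & = -\sqrt{\chi} \sum_{x,y \in B} a(y-x) \big(u(B \setminus x) - u(B \setminus y)\big), \label{A+} \\
\cA_- u(B) & = 2\sqrt{\chi} \sum_{x \notin B, \, y \in B} a(y-x) \, u(B \cup x). \label{A-}
\end{align}
The operator $\cS$ is symmetric, $\cA_0$ is antisymmetric, and $\cA_- = -\cA_+^*$. In the matrix of $\L$, the row and the column indexed by $B$ have $\ell^1$ norm at most $C|B|$.

Since the support of $p$ generates $\Z^d$, the transposition of $0$ and $z$ is a product of transpositions of pairs $x,y$ with $b(y-x) > 0$. Hence, for each fixed $z$,
\begin{equation}
\label{anyz}
\sum_x \|\nabla_{x,x+z} u\|^2 \le C \cE(u).
\end{equation}

\begin{lem}[Hardy inequality]
\label{hardy}
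For any $u$ of degree $n$,
$$
\sum_B u(B)^2 \sum_{x \neq y \in B} \frac{1}{|x-y|^2} \le C n \, \cE(u).
$$
\end{lem}
\begin{proof}
We may assume $u$ to be local. For $z \neq 0$, let
$$
h(z) = \Big( \sum_x \sum_{B \ni x, x+z} u(B)^2 \Big)^{1/2}.
$$
If $z, z' \neq 0$, the transposition of $x+z$ and $x+z'$ maps the sets containing $x$ and $x+z$ bijectively onto those containing $x$ and $x+z'$. By the triangle inequality,
$$
(h(z) - h(z'))^2 \le \sum_x \sum_{B \ni x,x+z} \big(u(B^{x+z,x+z'}) - u(B)\big)^2.
$$
By (\ref{anyz}), the sum of these terms over neighbours $z,z' \neq 0$ is at most $Cn \, \cE(u)$. Set $h(0) = h(e_1)$. The same bound then holds for the sum over all pairs of neighbours, since the neighbours of $0$ are joined by short paths avoiding $0$. We conclude by the Hardy inequality on $\Z^d$ (see \cite{rs}): for $d \ge 3$ and finitely supported $h$,
\[
\sum_{z \neq 0} \frac{h(z)^2}{|z|^2} \le C \sum_{|z-z'| = 1} (h(z) - h(z'))^2. \qedhere
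\]
\end{proof}

The Cauchy--Schwarz inequality in (\ref{A+}) and the lemma give
\begin{equation}
\label{graded}
|\la g_{n+1}, \cA_+ u_n \ra| \le C \sqrt{n+1} \ \cE(g_{n+1})^{1/2} \, \cE(u_n)^{1/2}.
\end{equation}
We also have $\cE(u_n) \le Cn \|u_n\|^2$. Bounding $\cS u_n$ and $\cA_0 u_n$ directly, and $\cA_\pm u_n$ by duality, we obtain
\begin{equation}
\label{Lbound}
\|\L u_n\| \le Cn \, \cE(u_n)^{1/2} \le C n^{3/2} \|u_n\|.
\end{equation}

Let $\cV_N$ be the space of functions with components of degrees $1,\ldots,N$. On this space, let $\L_N$ be $\L$ followed by the orthogonal projection onto $\cV_N$, and let $P_t^N = e^{t \L_N}$. The operator $\L_N$ is bounded, both in $L^2$ and on summable kernels. It commutes with translations and satisfies $\la u, \L_N u\ra = -\cE(u)$. In particular, $P_t^N$ is a contraction.

\begin{prop}
\label{trunc}
Let $f, g$ be local functions of mean zero, and $k \ge 1$. There exists $C > 0$ such that, whenever $f,g \in \cV_N$ and $t \ge 0$,
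$$
\|P_t f - P_t^N f\| + \Big| \sum_x \la g, \theta_x (P_t f - P_t^N f) \ra \Big| \le C t N^{-k}.
$$
\end{prop}
\begin{proof}
Let $u = P_t^N f$ and $\pi_n = (n+n_0)^{2k+3}$. By antisymmetry,
$$
\frac12 \, \partial_t \sum_n \pi_n \|u_n\|^2 = -\sum_n \pi_n \cE(u_n) + \sum_{n < N} (\pi_{n+1} - \pi_n) \la u_{n+1}, \cA_+ u_n \ra .
$$
We have $(\pi_{n+1}-\pi_n)\sqrt{n+1} \le C n_0^{-1/2} \pi_n$. By (\ref{graded}), the right-hand side is thus non-positive if $n_0$ is large enough in terms of $k$. With (\ref{Lbound}), we get $\|\cA_+ u_N\| \le C N^{-k} \|f\|$, where $C$ depends on $f$ only through its largest degree.

By (\ref{Lbound}), the space $\cV_N$ lies in the domain of the generator, and $\L u - \L_N u = \cA_+ u_N$. Duhamel's formula gives $\|P_t f - P_t^N f\| \le C t N^{-k} \|f\|$.

The sum in the statement converges absolutely, since the oscillations of $P_t f$ in the different coordinates are summable \cite[Theorem I.3.9]{ligg}. It is therefore the limit of $|\Lambda_R|^{-1} \la S_R g, (P_t - P_t^N) S_R f \ra$. It suffices to apply the previous bound to $S_R f$, noting that $\cN(f)$ and $\cN(g)$ are finite.
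\end{proof}

Sums over translations are best seen as scalar products. For translation invariant kernels, we let $\la u, u' \ra_* = \sum u(B) u'(B)$, where $B$ ranges over non-empty sets \emph{modulo translations}. We write $\|\cdot\|_*$ for the norm, and $\cE_*(u) = -\la u, \cS u\ra_*$. If $f$ and $g$ have summable kernels, then $\Sigma f = \sum_x \theta_x f$ is a translation invariant kernel, and
\begin{equation}
\label{star}
\la \Sigma f, \Sigma g \ra_* = \sum_x \la f, \theta_x g\ra = \lim_{R \to +\infty} \frac{\la S_R f, S_R g \ra}{|\Lambda_R|} .
\end{equation}
We will omit $\Sigma$ when no confusion can arise. The operator $\L_N$ acts on invariant kernels by the same formulas, and commutes with $\Sigma$. By (\ref{star}), Lemma~\ref{hardy} holds in this setting as well.

An invariant kernel of degree $1$ is constant, so it is annihilated by $\L_N$ and by its adjoint. Hence $P_t^N$ acts as a contraction on the space $\cH_N$ of invariant kernels with degrees $2,\ldots,N$ and finite norm. A set of cardinality $n$ contains $n(n-1)$ ordered pairs, so Lemma~\ref{hardy} implies that for $u \in \cH_N$,
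\begin{equation}
\label{hardydiam}
\sum_B \frac{|B|}{\diam(B)^2} \, u(B)^2 \le C \cE_*(u).
\end{equation}
The factor $|B|$ on the left is what will make our exponents independent of $N$.

\section{From exchanges to Nash inequality}
\label{s:nash}

\begin{lem}
\label{transl}
For any $u \in \cV_N$ and any $j$, we have $\|\theta_{e_j} u - u\|^2 \le C N \cE(u)$.
\end{lem}
\begin{proof}
List the points of a set $B$ as $x_1 > \cdots > x_n$ in the lexicographic order, and let
$$
B_i = \{x_1 + e_j, \ldots, x_i + e_j, x_{i+1}, \ldots, x_n\}.
$$
One passes from $B_{i-1}$ to $B_i$ by moving $x_i$ to the vacant site $x_i + e_j$. Moreover, the pair $(B_{i-1},x_i)$ determines $B$ and $i$, since the points already moved are those larger than $x_i$. Therefore
$$
\sum_B (u(B+e_j) - u(B))^2 \le N \sum_B \sum_{i=1}^{|B|} (u(B_i) - u(B_{i-1}))^2 \le N \sum_x \|\nabla_{x,x+e_j} u\|^2,
$$
and we conclude by (\ref{anyz}).
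\end{proof}

Let $M_R = S_R/|\Lambda_R|$. By the lemma and the triangle inequality,
\begin{equation}
\label{avg}
\|u - M_R u\|^2 \le C N R^2 \cE(u).
\end{equation}
We can now follow \cite[sections 3 and 4]{mourrat}.

\begin{prop}[Nash inequality]
\label{nash}
For any $u \in \cV_N$ with $\cN(u)$ finite,
$$
\|u\|^{2+4/d} \le C N \, \cE(u) \, \cN(u)^{2/d}.
$$
\end{prop}
\begin{proof}
For any real $R > 0$, we have $|\Lambda_{\lfloor R \rfloor}| \ge R^d$. By (\ref{avg}) and (\ref{defN}),
$$
\|u\|^2 \le C N R^2 \cE(u) + 2 R^{-d} \cN(u).
$$
It remains to choose $R^d = 4 \cN(u)/\|u\|^2$.
\end{proof}

\begin{prop}
\label{decay}
For any $f \in \cV_N$, any $t > 0$ and any integer $R \ge 1$,
$$
\|P_t^N f\|^2 \lesssim \frac{\cN(f)}{t^{d/2}}, \qquad \|P_t^N f - P_t^N M_R f\|^2 \lesssim \frac{R^2}{t} \, \frac{\cN(f)}{t^{d/2}}.
$$
\end{prop}
\begin{proof}
Let $u(t) = P_t^N f$. As $P_t^N$ is a contraction that commutes with $S_R$, we have $\cN(u(t)) \le \cN(f)$. Since $\partial_t \|u\|^2 = -2\cE(u)$, Proposition~\ref{nash} gives
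$$
\partial_t \|u\|^{-4/d} \ge c N^{-1} \cN(f)^{-2/d},
$$
and the first claim follows. For the same reason, $\|u(t) - M_R u(t)\|$ is non-increasing. By (\ref{avg}), its square is at most
\[
\frac{CNR^2}{t} \int_{t/2}^t \cE(u(s)) \, \d s \le \frac{CNR^2}{t} \|u(t/2)\|^2 . \qedhere
\]
\end{proof}

\section{A weighted estimate}
\label{s:weight}

We now work with invariant kernels, and study how fast they spread to sets of large diameter. We need a smooth version of the diameter that hardly changes when $\cA_+$ creates a point next to an existing one. For $R \ge N^3$ and $|B| \le N$, let
$$
\Delta(B) = \Big( \sum_{x,y \in B} (R^2 + |x-y|^2)^{N} \Big)^{1/(2N)}.
$$
Since $N^{1/N} \le 2$, the ratio of $\Delta(B)$ to $R + \diam(B)$ lies in $[1/2,2]$.

\begin{prop}
\label{davies}
Let $m \ge 1$. There exists $C > 0$ such that the following holds for any large enough $N$, any $R \ge N^3$, $2 \le M \le N$ and $\beta \in (0,m]$. If $g = \Delta^\beta u$ belongs to $\cH_M$, then
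$$
\la \Delta^{2\beta} u, \L_M u \ra_* \le -\frac12 \cE_*(g) + C \beta I(g), \qquad \text{where } I(g) = \sum_B \frac{|B|}{\Delta(B)^2} \, g(B)^2.
$$
\end{prop}
\begin{proof}
We first gather some properties of $\psi = \beta \ln \Delta$, which we view as a smooth function of $|B|$ points in $\R^d$. Let $\lambda_{xy} = (R^2+|x-y|^2)^{1/2}$ and $Z = \Delta^{2N} = \sum \lambda_{xy}^{2N}$. Write $\partial_x^k$ for the derivatives of order $k$ with respect to the point $x$. By H\"older's inequality, for $k = 1,2,3$,
$$
\sum_{x \in B} |\partial_x^k Z| \le C N^k \sum_{x,y \in B} \lambda_{xy}^{2N-k} \le C (N/\Delta)^k Z,
$$
and therefore $\sum_x |\partial_x^k \psi| \le C \beta N^{k-1} \Delta^{-k}$.

For $x \in B$ and $|z| \le r$, let $\psi_{x,z}(B)$ be the increment of $\psi$ when $x$ is moved to $x+z$, whether or not this site belongs to $B$. We expand it to second order in $z$. The sum of the remainders is at most $C\beta N^3 \Delta^{-3} \le C \beta \Delta^{-2}$. We obtain
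\begin{equation}
\label{psi1}
\sum_{x \in B} \sum_{|z| \le r} |\psi_{x,z}(B)| \le \frac{C\beta}{\Delta(B)}, \qquad \Big| \sum_{x \in B} \sum_z a(z) \psi_{x,z}(B) \Big| \le \frac{C \beta}{\Delta(B)^2}.
\end{equation}
In the second sum, the first-order terms have cancelled because $\psi$ is translation invariant, and the second-order terms because $a$ is odd.

Next, let $x,y \in B$ with $0 < |x-y| \le r$. For any $z$, we have $\lambda_{xz} \le (1+r/R)\lambda_{yz}$, so that $Z(B) \le C Z(B \setminus x)$. Hence $\tau_x = \psi(B) - \psi(B \setminus x)$ satisfies
\begin{equation}
\label{psi2}
0 \le \tau_x \le C\beta/N, \qquad \tau_y - \tau_x = \psi_{x,y-x}(B \setminus y).
\end{equation}

The quantity to be bounded is the sum of $\L_M(B,B') g(B) g(B') e^{\psi(B) - \psi(B')}$ over pairs $(B,B')$ modulo translations. The exponential can be replaced by a hyperbolic cosine in the symmetric part, and by a hyperbolic sine in the antisymmetric part. By (\ref{psi1}), the contribution of $\cS$ is at most
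$$
-\cE_*(g) + C \sum_B g(B)^2 \sum_{x,z} \psi_{x,z}(B)^2 \le -\cE_*(g) + C \beta^2 I(g).
$$

The contribution of $\cA_0$ is
$$
-(1-2\rho) \sum_B \sum_{x \in B, \, x+z \notin B} a(z) \, g(B) \, g(B^{x,x+z}) \sinh \psi_{x,z}(B).
$$
Replacing $g(B^{x,x+z})$ by $g(B)$ costs at most $C\beta \cE_*(g)^{1/2} I(g)^{1/2}$. Replacing the hyperbolic sine by its argument then costs $C\beta^2 I(g)$. The condition $x+z \notin B$ matters only for sets with two points within distance $r$, so by Lemma~\ref{hardy}, removing it costs $C\beta R^{-1} N \cE_*(g)$. What remains is at most $C\beta I(g)$, by the second bound in (\ref{psi1}).

Finally, the contribution of $\cA_+ + \cA_-$ is
$$
-2\sqrt{\chi} \sum_{3 \le |B| \le M} g(B) \sum_{x,y \in B} a(y-x) \big[ g(B \setminus x) \sinh \tau_x - g(B \setminus y) \sinh \tau_y \big].
$$
By (\ref{psi2}), the absolute value of the bracket is at most
$$
C \beta N^{-1} |g(B \setminus x) - g(B \setminus y)| + C |\psi_{x,y-x}(B \setminus y)| \, |g(B \setminus y)|.
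$$
The Cauchy--Schwarz inequality, Lemma~\ref{hardy} and (\ref{psi1}) bound this contribution by
$$
C \beta \sum_{2 \le n < M} \sqrt{n} \ \cE_*(g_{n+1})^{1/2} \big( N^{-1} \cE_*(g_n)^{1/2} + \|g_n/\Delta\|_* \big).
$$
Altogether, we have the upper bound
$$
-\cE_*(g) + C\beta \big( N^{-1/2} \cE_*(g) + \cE_*(g)^{1/2} I(g)^{1/2} + I(g) \big),
$$
which gives the result for large $N$.
\end{proof}

Below, $\diam^m u$ stands for the kernel $B \mapsto \diam(B)^m u(B)$.

\begin{cor}
\label{loc}
Let $m \ge 1$, and let $f \in \cH_M$ be finitely supported modulo translations. For any $t \ge 0$, and uniformly over $M \le N$,
$$
\|\diam^m P_t^M f\|_* \lesssim (1+t)^{m/2}.
$$
\end{cor}
\begin{proof}
Take $R = N^3 \sqrt{1+t}$. The operator $\L_M$ is bounded for the norm $\|\Delta^m \cdot\|_*$. As $I(g) \le N R^{-2} \|g\|_*^2$, Proposition~\ref{davies} and Gronwall's lemma give
\[
\|\Delta^m P_t^M f\|_* \le C \|\Delta^m f\|_* \le C R^m. \qedhere
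\]
\end{proof}

\section{Correctors}
\label{s:corr}

We define the local functions
$$
w_j = -\sqrt{\chi} \sum_z z_j \, a(z) \, \xi_0 \xi_z .
$$
The kernel $\Sigma (W_j - \td W_j(\rho))$ is equal to $\sqrt{\chi} \, v_j$ in degree $1$, and to $\sqrt{\chi} \, \Sigma w_j$ in degree~$2$. By Proposition~\ref{trunc}, for any $k$ and any $M \ge 2$,
\begin{equation}
\label{Gammatrunc}
|\Gamma_{ij}(t) - \chi \la w_i, P_t^M w_j \ra_*| \le C t M^{-k}.
\end{equation}

\begin{prop}
\label{corr}
There exist $\gamma > 0$ and symmetric matrices $(D_M)_{M \ge 2}$, with $D_1 \le D_M \le C \, \mathrm{Id}$, such that the following holds.
\begin{enumerate}
\item For any $2 \le M \le N$ and any integer $\ell \ge r$, there exist $\phi_1,\ldots,\phi_d \in \cH_M$, supported on sets of diameter at most $\ell$, such that $\|\phi_j\|_* \le C\ell$ and, with $\zeta_j = w_j + \L_M \phi_j$,
$$
\|\diam \zeta_j\|_* + \big| D_1 + \sym \big(\la w_i, \phi_j \ra_*\big)_{i,j} - D_M \big| \lesssim \ell^{-\gamma}.
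$$
\item The limit in (\ref{GK}) exists, and for any $k$, we have $|D_M - D| \le C M^{-k}$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\mu \in (0,1]$, let $\phi_j^\mu = (\mu - \L_M)^{-1} w_j \in \cH_M$. By Corollary~\ref{loc}, for any $m \ge 1$,
\begin{equation}
\label{highmom}
\|\diam^m \phi_j^\mu\|_* \lesssim \mu^{-1-m/2}.
\end{equation}
Inequality (\ref{hardydiam}) shows that $I(g) \le C \cE_*(g)$, and also that
\begin{equation}
\label{dual}
|\la g, h \ra_*| \le C \cE_*(g)^{1/2} \|\diam h\|_* .
\end{equation}
We apply Proposition~\ref{davies} with $m = 1$ and $R = N^3$. For some small $\beta \in (0,1)$ \emph{that does not depend on $N$}, the kernel $g = \Delta^\beta \phi_j^\mu$ satisfies
$$
\mu \|g\|_*^2 + \frac14 \cE_*(g) \le \la g, \Delta^\beta w_j \ra_* \lesssim \cE_*(g)^{1/2}.
$$
Hence $\|\diam^\beta \phi_j^\mu\|_* \lesssim \mu^{-1/2}$. Interpolating with (\ref{highmom}), we get $\|\diam \phi_j^\mu\|_* \lesssim \mu^{-\alpha}$, where
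$$
\alpha = \frac12 + \frac{1-\beta}{m-\beta} \cdot \frac{m+1}{2} \xrightarrow[m \to +\infty]{} 1 - \frac{\beta}{2}.
$$
With $\gamma = \beta/4$ and a fixed large $m$, this yields
\begin{equation}
\label{rate}
\|\diam \phi_j^\mu\|_* \lesssim \mu^{\gamma-1}.
\end{equation}

If $(\mu - \L_M) u = h$, then $\cE_*(u) \le \la u,h\ra_*$, and two uses of (\ref{dual}) give $|\la w_i, u\ra_*| \le C \|\diam h\|_*$. Taking $h = w_j$, we see that the matrix
$$
D_M(\mu) = D_1 + \sym \big( \la w_i, \phi_j^\mu \ra_* \big)_{i,j}
$$
is bounded uniformly in $M$ and $\mu$. It is at least $D_1$, since $\la u,h\ra_* \ge 0$. Taking $h = \phi_j^\mu$, we get $|\partial_\mu D_M(\mu)| \lesssim \mu^{\gamma-1}$. Thus $D_M(\mu)$ has a limit $D_M$ as $\mu$ tends to $0$, and $|D_M(\mu) - D_M| \lesssim \mu^\gamma$.

Now let $\mu = 1/\ell$ and $\phi_j = \phi_j^\mu \1_{\{\diam \le \ell\}}$. We have $\|\phi_j\|_* \le \ell \|w_j\|_*$ and $\la w_i, \phi_j \ra_* = \la w_i, \phi_j^\mu \ra_*$. By (\ref{highmom}) with $m = 6$, we have $\|\diam (\phi_j^\mu - \phi_j)\|_* \lesssim \ell^{-1}$. The operator $\L_M$ changes diameters by at most $r$, so its norm for $\|\diam \cdot\|_*$ is at most $CN$. The first claim then follows from (\ref{rate}) and the identity
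$$
\zeta_j = \mu \phi_j^\mu - \L_M(\phi_j^\mu - \phi_j).
$$

Let $D(\mu)$ be the expression for $D$ in (\ref{GK}) before the limit is taken. For large $M$, we use (\ref{Gammatrunc}) and the above with $N = M$ to obtain
$$
|D(\mu) - D_M| \le C \mu^{-2} M^{-k} + C M^K \mu^\gamma,
$$
where $k$ is arbitrary and $K$ does not depend on $k$. Applying this to $M$ and $M+1$ with $\mu = M^{-k/3}$, we see that $D_M$ converges faster than any power of $M$. Taking for $M$ a small power of $1/\mu$ shows that $D(\mu)$ has the same limit.
\end{proof}

\section{Semi-groups comparison}
\label{s:comp}

Let $\cK_N$ be the orthogonal sum, over $1 \le n \le N$, of the spaces of symmetric functions on $(\Z^d)^n$, with $\|U\|^2 = \frac{1}{n!} \sum U(x_1,\ldots,x_n)^2$. We identify $\cV_N$ isometrically with the subspace of functions that vanish whenever two variables coincide, and write $J$ for the orthogonal projection onto it.

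The \emph{symbol} of a convolution operator on $\Z^d$ is its eigenvalue on $x \mapsto e^{\ii k \cdot x}$, for $k \in [-\pi,\pi]^d$. For $M \ge 1$, let
$$
\sigma_M(k) = \ii \sum_j v_j \sin k_j - \sum_{i,j} (D_M)_{ij} (e^{\ii k_i} - 1)(e^{-\ii k_j} - 1).
$$
Uniformly in $M$, we have
\begin{equation}
\label{symbol}
\operatorname{Re} \sigma_M(k) \le -c|k|^2, \qquad \sigma_M(k) = \ii v \cdot k - k \cdot D_M k + O(|k|^3).
\end{equation}
We define a contraction semi-group $\ov P_t$ on $\cK_N$. In degree $n$, it acts on each variable with the symbol $\exp(t \sigma_{N-n+1})$. The index $N-n+1$ is the degree that the truncation leaves to one point in the presence of $n-1$ others.

Changing $a$ into $-a$ changes the signs of $v$ and $w_j$, and turns $\L_M$ into its adjoint. It therefore leaves $D_M$ unchanged, and turns both $P_t^N$ and $\ov P_t$ into their adjoints. Every estimate below thus holds for the adjoints too.

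\begin{thm}
\label{comp}
There exists $\delta_0 \in (0,1/2)$ such that for any $u \in \cV_N$ and any $t \ge 1$,
$$
\|P_t^N u - \ov P_t u\| \lesssim t^{-\delta_0} \|u\|.
$$
The same holds for $u \in \cH_N$, with the norm $\|\cdot\|_*$.
\end{thm}

We first treat smooth initial data. Let $H_s$ be the heat semi-group on $\cK_N$, which acts on each variable with the symbol $\exp(-s \sum_j |e^{\ii k_j}-1|^2)$.

\begin{lem}
\label{twoscale}
There exists $\gamma' \in (0,1]$ such that for any $U_0 \in \cK_N$, $s \ge 1$ and $t \ge 0$,
$$
\|P_t^N J H_s U_0 - \ov P_t H_s U_0\| \lesssim s^{-\gamma'} (1+t/s) \|U_0\|.
$$
\end{lem}
\begin{proof}
We may assume that $U_0$ has a single degree $n$ and norm $1$. Let $U = \ov P_t H_s U_0$, $\eps = s^{-1/2}$ and $M = N-n+1$. Let $\ell \ge r$ be an integer, to be chosen at the end.

Let $T$ be a convolution operator acting on one or two of the variables, whose symbol is $O(|k|^q)$ with $q \le 3$. For any $L \ge 1$ and any $i \neq j$,
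\begin{equation}
\label{smooth}
\|TU\| \le C\eps^q, \qquad \|\1_{\{|x_i - x_j| \le L\}} TU\| \le C \eps^q (L\eps)^{d/2}.
\end{equation}
The first bound follows from Plancherel's identity. For the second, write $H_s = H_{s/2}H_{s/2}$, and use that the heat kernel in the variable $x_j$ has $\ell^2$ norm at most $C\eps^{d/2}$. Since $d \ge 3$, we have $\eps^{1+d/2} \le \eps^{5/2}$.

We say that a function is an error
\begin{itemize}
\item \emph{of the first kind} if its norm is $\lesssim \ell^K \eps^{5/2}$;
\item \emph{of the second kind} if its norm is $\lesssim \ell^K \eps^{2}$, and its kernel is supported on sets containing two points within distance $2\ell$.
\end{itemize}
To recognize them, we use the following observation. Suppose that $g$ has mean zero and depends only on the sites of a finite set $\Lambda$, that $F_x$ does not depend on the sites of $x + \Lambda$, and that the degrees of $(\theta_x g) F_x$ are at most $N+1$. A set $B$ appears in $(\theta_x g) F_x$ only if it meets $x+\Lambda$, so
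\begin{equation}
\label{ortho}
\Big\| \sum_x (\theta_x g) F_x \Big\|^2 \le (N+1) |\Lambda| \, \|g\|^2 \sum_x \|F_x\|^2 .
\end{equation}

\emph{The approximate solution.} With $B$ ranging over sets of cardinality $n-1$, define
$$
F_{j,x} = \sum_{B \cap (x + \Lambda_{4\ell}) = \emptyset} \big(U(x+e_j,B) - U(x,B)\big) \xi_B, \qquad [g]_j = \sum_x (\theta_x g) F_{j,x}.
$$
By (\ref{smooth}), we have $\sum_x \|F_{j,x}\|^2 \lesssim \eps^2$ and, for $y \in \Lambda_{2\ell}$,
\begin{equation}
\label{Fbounds}
\sum_x \Big( \|\partial_t F_{j,x}\|^2 + \cE(F_{j,x}) + \|F_{j,x-y} - F_{j,x}\|^2 \Big) \lesssim \ell^K \eps^4 .
\end{equation}
Indeed, each term involves either a second difference of $U$, or a first difference at a place where two variables are within distance $C\ell$.

Call a set \emph{rooted} if its smallest point in the lexicographic order is $0$. We take $\phi_j$ and $\zeta_j$ from Proposition~\ref{corr}, and turn them into local functions by restricting their kernels to rooted sets. Let
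$$
\td u = JU + \sum_j [\phi_j]_j \in \cV_N.
$$
If $n = N$, we take $\phi_j = 0$; the truncation then removes $\cA_+ JU$, and only the terms $\cS$, $\cA_0$ and $\cA_-$ below are present. By (\ref{smooth}) and (\ref{ortho}),
\begin{equation}
\label{close}
\|\td u - U\| \lesssim \ell^K \eps.
\end{equation}
By (\ref{Fbounds}), the difference $\partial_t \td u - J \partial_t U$ is an error of the second kind. We now compute $\L_N \td u$.

\emph{The action of $\L$ on $JU$.} In $(\cS+\cA_0)JU$, restoring the jumps that are forbidden by exclusion produces an error of the first kind. The resulting operator is a sum over the variables of the operator with symbol
$$
\sum_z \big(b(z) + (1-2\rho)a(z)\big)(e^{\ii k \cdot z} - 1) = \sigma_1(k) + O(|k|^3).
$$
Since $a$ is odd, formula (\ref{A-}) can be written as
$$
\cA_- JU(B) = 2\sqrt{\chi} \sum_{y \in B} \sum_{x \in \Z^d} a(y-x) \big(1 - \tfrac12 \1_{\{x \in B\}}\big) \big(U(x,B) - U(y,B)\big),
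$$
which is an error of the first kind. Lastly,
$$
\cA_+ JU = -\sqrt{\chi} \sum_{x,z} a(z) \, \xi_x \xi_{x+z} \sum_{B \not\ni x,x+z} \big(U(x+z,B) - U(x,B)\big) \xi_B .
$$
We replace the increment by $\sum_j z_j (U(x+e_j,B) - U(x,B))$, and discard the sets $B$ that meet $x+\Lambda_{4\ell}$. By (\ref{smooth}) and (\ref{ortho}), this shows that $\cA_+ JU = \sum_j [w_j]_j$ up to an error of the second kind.

\emph{The action of $\L$ on the corrector.} No jump joins a site on which $\theta_x \phi_j$ depends to a site on which $F_{j,x}$ depends. Therefore
$$
\L [\phi_j]_j = [\L \phi_j]_j + \sum_x (\theta_x \phi_j) \, \L F_{j,x}.
$$
The function $\L F_{j,x}$ does not depend on the sites of $x+\Lambda_{2\ell}$, and the degrees of $\phi_j$ are at least $2$. By (\ref{Lbound}), (\ref{ortho}) and (\ref{Fbounds}), the last sum is an error of the second kind.

After projection onto $\cV_N$, we are left with $\sum_j ([g_j]_j + [h_j]_j)$. Here $g_j$ is the component of degree $1$ of $w_j + \L \phi_j$, and $h_j$ gathers its components of degrees $2,\ldots,M$.

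By (\ref{A-}), we have $g_j(y) = 2\sqrt{\chi} \sum_x a(y-x) \phi_j(\{x,y\})$. This kernel is supported in $\Lambda_r$, is bounded by $C\ell$, and satisfies
$$
\sum_y g_j(y) = 0, \qquad \sum_y y_i \, g_j(y) = -\la w_i, \phi_j \ra_* .
$$
In $\sum_j [g_j]_j$, weakening the constraint on $B$ to the requirement that all points be distinct produces an error of the first kind. We then obtain a sum over the variables of the operator with symbol
$$
\sum_{j,y} g_j(y) e^{-\ii k \cdot y} (e^{\ii k_j} - 1) = -\sum_{i,j} k_i k_j \la w_i, \phi_j \ra_* + O(\ell |k|^3).
$$
By Proposition~\ref{corr}, the sum of this symbol and $\sigma_1$ differs from $\sigma_M$ by $\lesssim \ell^{-\gamma}|k|^2 + \ell |k|^3$. Hence
$$
\Big\| (\cS + \cA_0) JU + \sum_j [g_j]_j - J \partial_t U \Big\| \lesssim \ell^K \eps^{5/2} + \ell^{-\gamma} \eps^2 .
$$

We turn to $h_j$. Sorting sets according to their smallest point, we write $h_j = \sum_{y \in \Lambda_{2\ell}} \theta_y h_j^y$. Each $h_j^y$ is supported on rooted sets of diameter at most $2\ell$, and $\|h_j^y\| \lesssim \ell$. By the definition of $\zeta_j$, we have $\sum_y h_j^y = \zeta_j$. Thus
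$$
[h_j]_j - [\zeta_j]_j = \sum_y \sum_x (\theta_x h_j^y) (F_{j,x-y} - F_{j,x}),
$$
which is an error of the second kind.

For $[\zeta_j]_j$, we cannot afford to lose a power of $\ell$. For $f \in \cV_N$, we have
$$
\la f, [\zeta_j]_j \ra = \sum_{x,A,B} \zeta_j(A) \, F_{j,x}(B) \, f((x+A) \cup B),
$$
where $A \subseteq \Lambda_{2\ell}$ is rooted with $|A| \ge 2$, and $B$ avoids $x+\Lambda_{4\ell}$. The set $(x+A) \cup B$ and its point $x$ determine $A$ and $B$. Moreover, this set contains another point within distance $\diam(A)$ of $x$. By Lemma~\ref{hardy},
$$
\sum_{x,A,B} \frac{f((x+A) \cup B)^2}{\diam(A)^2} \lesssim \cE(f).
$$
The Cauchy--Schwarz inequality then gives $|\la f, [\zeta_j]_j \ra| \lesssim \ell^{-\gamma} \eps \, \cE(f)^{1/2}$.

\emph{Conclusion.} By Lemma~\ref{hardy} again, the scalar product of $f$ with an error of the second kind is $\lesssim \ell^K \eps^2 \cE(f)^{1/2}$. We have shown that for any $f \in \cV_N$,
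$$
|\la f, (\partial_t - \L_N) \td u \ra| \lesssim (\ell^K \eps^{1/2} + \ell^{-\gamma}) \big( \eps^2 \|f\| + \eps \, \cE(f)^{1/2} \big).
$$
We choose $\ell = \lceil r \eps^{-c} \rceil$ with $c$ small. The first factor, and the right-hand side of (\ref{close}), are then at most $C s^{-\gamma'}$ for some $\gamma' \in (0,1]$. For $f = \td u(t) - P_t^N \td u(0)$, we get
$$
\tfrac12 \partial_t \|f\|^2 = -\cE(f) + \la f, (\partial_t - \L_N) \td u \ra \lesssim s^{-1-\gamma'} \|f\| + s^{-1-2\gamma'}.
$$
Hence $\|f\| \lesssim s^{-\gamma'} (t/s + \sqrt{t/s})$. Together with (\ref{close}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comp}]
Define $s$ by $t = s^{1+\gamma'/2}$, and let $\delta_0 = \gamma'/(4+2\gamma')$, so that $s/t = t^{-2\delta_0}$. For any $t' \le t$, the lemma gives
\begin{equation}
\label{step1}
\|P_{t'}^N J H_s u - \ov P_{t'} H_s u\| \lesssim t^{-2\delta_0} \|u\|.
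\end{equation}
By the spectral theorem, $\|u - H_s u\|^2$ is at most $s$ times the Dirichlet form of $u$ for the heat semi-group. This form is $\lesssim \cE(u)$: we use (\ref{anyz}) for jumps to a vacant site, and Lemma~\ref{hardy} for the others. Since $Ju = u$, we obtain, for $t' \le t$,
\begin{equation}
\label{step2}
\|P_{t'}^N u - \ov P_{t'} u\| \lesssim t^{-\delta_0} \big( \|u\| + \sqrt{t \, \cE(u)} \big).
\end{equation}

We remove the Dirichlet form by duality. Let $h \in \cV_N$ have norm $1$. As $2\int_0^{t/2} \cE((P_{t'}^N)^* h) \, \d t' \le 1$, there exists $t' \le t/2$ such that $h' = (P_{t'}^N)^* h$ satisfies $t \, \cE(h') \le 1$. For $g \in \cV_N$, we have $\la h, P_t^N g\ra = \la (P_{t-t'}^N)^* h', g \ra$. Applying (\ref{step2}) to the adjoints and to $h'$, and taking the supremum over $h$, we get
$$
\|P_t^N g\| \lesssim \|\ov P_{t/2} \, g\| + t^{-\delta_0} \|g\|.
$$
We use this with $g = u - JH_s u$. By (\ref{symbol}) and (\ref{smooth}),
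$$
\|\ov P_{t/2} (u - H_s u)\| \le C \frac{s}{t} \|u\|, \qquad \|H_s u - J H_s u\| \lesssim s^{-d/4} \|u\|.
$$
Hence both $\|P_t^N g\|$ and $\|\ov P_t(u - H_s u)\|$ are $\lesssim t^{-\delta_0} \|u\|$. With (\ref{step1}), this proves the first claim.

For local $u$, we apply it to $S_R u$, divide by $|\Lambda_R|^{1/2}$ and use (\ref{star}), which holds equally for summable elements of $\cK_N$. The second claim follows by density.
\end{proof}

\section{Variance decay and local limit theorem}
\label{s:var}

\begin{proof}[Proof of Theorems~\ref{main:var} and \ref{main:llt}]
We may assume that $f$ and $g$ have mean zero, and that $t$ is large. The Fourier transforms of their kernels are smooth. By (\ref{symbol}), we have $\|\ov P_t f_n\| \le C t^{-nd/4}$, and
$$
\|\ov P_t f - \ov P_t M_R f\| \le C R \, t^{-1/2-d/4}.
$$
Proposition~\ref{decay} gives the same bound for $P_t^N$, up to a power of $N$. We apply Theorem~\ref{comp} to $M_R f$, whose norm is at most $C R^{-d/2}$, and get
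$$
\|P_t^N f - \ov P_t f\| \lesssim R \, t^{-1/2-d/4} + t^{-\delta_0} R^{-d/2}.
$$
The choice $R = \lfloor t^{1/2 - \delta_0/d} \rfloor$ leads to
\begin{equation}
\label{L2comp}
\|P_t^N f - \ov P_t f\| \lesssim t^{-d/4-\delta_0/d}.
\end{equation}
Writing $\la g, \theta_x P_t^N f \ra = \la (P_{t/2}^N)^* g, \theta_x P_{t/2}^N f \ra$ and using (\ref{L2comp}) on both factors, we also obtain
\begin{equation}
\label{covcomp}
\sup_x |\la g, \theta_x P_t^N f \ra - \la g, \theta_x \ov P_t f \ra| \lesssim t^{-d/2-\delta_0/d}.
\end{equation}

We now let $N = \lceil t^c \rceil$, where $c > 0$ is so small that the powers of $N$ implicit in (\ref{L2comp}) and (\ref{covcomp}) are $O(t^{\delta_0/(2d)})$. By Proposition~\ref{trunc}, replacing $P_t^N$ by $P_t$ costs $O(t^{-d})$. By Proposition~\ref{corr}, we have $|D_N - D| \le C/t$.

It remains to evaluate $\ov P_t f$. The components of degree $n \ge 2$ contribute $O(t^{-d/2})$ to its norm, and $O(t^{-d})$ to $\la g, \theta_x \ov P_t f\ra$. For degree $1$, note that
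\begin{equation}
\label{ftilde}
\td f(\rho') = \sum_B f(B) \Big( \frac{\rho'-\rho}{\sqrt{\chi}} \Big)^{|B|},
\end{equation}
so that $\hat f_1(k) = \sum_y f(\{y\}) e^{-\ii k \cdot y}$ equals $\sqrt{\chi} \, \td f' + O(|k|)$. By (\ref{symbol}), on $[-\pi,\pi]^d$,
$$
\big| \hat f_1(k) e^{t \sigma_N(k)} - \sqrt{\chi} \, \td f' \, e^{\ii t v \cdot k - t k \cdot D k} \big| \le C t^{-1/2} e^{-ct|k|^2}.
$$
By the Poisson summation formula, $e^{\ii t v \cdot k - t k \cdot D k}$ is the Fourier transform of $(G_t(-x))_{x \in \Z^d}$, up to an error $O(e^{-ct})$. Plancherel's identity gives Theorem~\ref{main:var}, since
\begin{equation}
\label{gauss}
\int_{\R^d} e^{-2t k \cdot Dk} \, \frac{\d k}{(2\pi)^d} = \kappa \, t^{-d/2}.
\end{equation}
Fourier inversion gives $\la g_1, \theta_x \ov P_t f_1 \ra = \chi \td f' \td g' G_t(x) + O(t^{-(d+1)/2})$ uniformly in $x$, and Theorem~\ref{main:llt} follows.
\end{proof}

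\section{Long-time tails}
\label{s:tail}

Spatial averaging has no effect on invariant kernels. In its place, we use Corollary~\ref{loc} and a conservation law.

We describe an invariant function $U$ of degree $n \ge 2$ by the variables $y_i = x_i - x_1$, $2 \le i \le n$, so that $\|U\|_*^2 = \frac{1}{n!} \sum U(0,y_2,\ldots,y_n)^2$. After Fourier transform in these variables, $\ov P_t$ is the multiplication by
\begin{equation}
\label{mult}
\exp\Big( t \sum_{i=1}^n \sigma_{N-n+1}(k_i) \Big), \qquad k_1 = -(k_2+\cdots+k_n) \mod 2\pi.
\end{equation}
We define the \emph{mass} $\ms(U) = \frac12 \sum_y U_2(0,y)$. It is preserved by $\ov P_t$. It is also preserved by $P_t^N$ on summable elements of $\cH_N$, because $\cS$, $\cA_0$ and $\cA_+$ annihilate the constant kernel of degree $2$. Finally, let $\omega_s = 1 + |y_2|/\sqrt{s}$.

\begin{lem}
\label{free}
Let $U$ be invariant, with degrees $2,\ldots,N$, and let $s \ge 1$.
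\begin{enumerate}
\item For any integer $m \ge 0$ and any $t \le s$, we have $\|\omega_s^m \ov P_t U\|_* \le C \|\omega_s^m U\|_*$.
\item If $\ms(U) = 0$, then for any $t \ge s$, we have $\|\ov P_t U\|_* \le C (s/t)^{d/4+1/2} \|\omega_s^{2d} U\|_*$.
\end{enumerate}
\end{lem}
\begin{proof}
We may consider each degree separately. Multiplying by $y_2$ amounts to differentiating in $k_2$. The derivative of the exponent in (\ref{mult}) is $t (\nabla \sigma(k_2) - \nabla \sigma(k_1))$, which is $O(t|k_1| + t|k_2|)$, and its higher derivatives are $O(t)$. By (\ref{symbol}), the derivatives of order $q$ of (\ref{mult}) are thus $O(s^{q/2})$ for $t \le s$. The first claim follows from Leibniz's rule.

For the second, suppose that $n = 2$. As the mass vanishes,
$$
|\hat U(k)| \le |k| \sum_y |y| \, |U(0,y)| \le C |k| \, s^{d/4+1/2} \|\omega_s^{2d} U\|_*,
$$
and we integrate the square of this bound against $e^{-ct|k|^2}$. If $n \ge 3$, we bound the modulus of (\ref{mult}) by $e^{-ct(|k_2|^2+|k_3|^2)}$. For fixed $k_2$ and $k_3$, the norm of $\hat U$ in the other variables (including the factor $1/\sqrt{n!}$) is at most
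$$
\sum_{y_2,y_3} \|U(0,y_2,y_3,\cdot)\| \le C s^{d/2} \|\omega_s^{2d} U\|_*,
$$
by the Cauchy--Schwarz inequality and the symmetry of $U$. This yields the factor $(s/t)^{d/2}$, which is smaller than required.
\end{proof}

\begin{prop}
\label{starcomp}
Let $f \in \cH_N$ be finitely supported modulo translations. For any $t \ge 1$,
$$
\|P_t^N f - \ov P_t f\|_* \lesssim t^{-d/4-\delta_0/2}.
$$
\end{prop}
\begin{proof}
Let $u(t) = P_t^N f$. We will show that for any $\alpha \in [0,d/4]$,
\begin{equation}
\label{boot}
\sup_{t \ge 1} t^{\alpha} \|u(t)\|_* \lesssim 1 \quad \Longrightarrow \quad \sup_{t \ge 1} t^{\alpha+\delta_0/2} \|u(t) - \ov P_t f\|_* \lesssim 1.
\end{equation}
The hypothesis holds for $\alpha = 0$. As $\|\ov P_t f\|_* \le C t^{-d/4}$, the conclusion implies the hypothesis with $\alpha$ replaced by $\min(\alpha+\delta_0/2,d/4)$. The proposition thus follows after a number of steps that depends only on $d$ and $\delta_0$.

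Write $t = 2^q t_0$ with $t_0 \in [1,2)$, and let $t_j = 2^j t_0$. We define
$$
E_0 = u(t_0) - \ov P_{t_0} f, \qquad E_j = u(t_j) - \ov P_{t_{j-1}} u(t_{j-1}) \quad (j \ge 1),
$$
so that
$$
u(t) - \ov P_t f = \sum_{j=0}^q \ov P_{t-t_j} E_j.
$$
Each $E_j$ has zero mass. By Theorem~\ref{comp} and the hypothesis, $\|E_j\|_* \lesssim t_j^{-\alpha-\delta_0}$. By Corollary~\ref{loc} and the first part of Lemma~\ref{free}, $\|\omega_{t_j}^m E_j\|_* \lesssim 1$ for any fixed $m$. For $m$ large enough, H\"older's inequality gives
$$
\|\omega_{t_j}^{2d} E_j\|_* \lesssim t_j^{-(\alpha+\delta_0)(1-2d/m)} \le t_j^{-\alpha-\delta_0/2}.
$$
For $j < q$, we have $t-t_j \ge t/2 \ge t_j$, so the second part of Lemma~\ref{free} applies. Therefore
$$
\|u(t) - \ov P_t f\|_* \lesssim \sum_{j=0}^q (t_j/t)^{d/4+1/2} \, t_j^{-\alpha-\delta_0/2} \le C t^{-\alpha-\delta_0/2},
$$
since $\alpha + \delta_0/2 < d/4+1/2$. This is (\ref{boot}).
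\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:tail}]
We may assume that $f$ and $g$ have mean zero. Let $F, F' \in \cH_N$ be the parts of degree at least $2$ of $\Sigma f$ and $\Sigma g$. By (\ref{star}) and (\ref{ftilde}),
$$
\sum_x \la g, \theta_x P_t^N f \ra = \chi \td f' \td g' + \la (P_{t/2}^N)^* F', P_{t/2}^N F \ra_* .
$$
By Proposition~\ref{starcomp}, applied to both factors, the last term differs from $\la F', \ov P_t F\ra_*$ by $\lesssim t^{-d/2-\delta_0/2}$. As before, we let $N$ be a small power of $t$. This error is then $O(t^{-d/2-\delta_0/4})$, we have $|D_{N-1} - D| \le C/t$, and Proposition~\ref{trunc} allows us to replace $P_t^N$ by $P_t$.

By (\ref{mult}), the degrees $n \ge 3$ contribute $O(t^{-d})$ to $\la F', \ov P_t F\ra_*$. Degree $2$ contributes
$$
\frac12 \int_{[-\pi,\pi]^d} \ov{\hat F'_2(k)} \, \hat F_2(k) \, e^{t \sigma_{N-1}(k) + t \sigma_{N-1}(-k)} \, \frac{\d k}{(2\pi)^d}.
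$$
The velocity $v$ cancels in the exponent. By (\ref{ftilde}), we have $\hat F_2(0) = 2\ms(F) = \chi \td f''$, and likewise $\hat F'_2(0) = \chi \td g''$. By (\ref{symbol}) and (\ref{gauss}), this contribution equals
\[
\frac{\chi^2}{2} \td f'' \td g'' \kappa \, t^{-d/2} + O(t^{-(d+1)/2}). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:cor}]
We have $\td W_i(\rho) = \dr_i \, \rho(1-\rho)$, so that $\td W_i' = v_i$ and $\td W_i'' = -2\dr_i$. The asymptotics of $\Gamma$ thus follow from Theorem~\ref{main:tail}. The finite-time Green--Kubo formula (see \cite{loy,lqsy} and \cite[Appendix]{qv}) states that
$$
\cov(Q_t) = 2 D_1 t + \frac{2}{\chi} \int_0^t (t-s) \sym \Gamma(s) \, \d s.
$$
Since $\Gamma$ is integrable, comparing with (\ref{GK}) gives
$$
2Dt - \cov(Q_t) = \frac{2}{\chi} \int_0^{+\infty} \min(s,t) \sym \Gamma(s) \, \d s.
$$
To conclude, we note that $\int_1^{+\infty} \min(s,t) s^{-d/2} \, \d s$ equals $4\sqrt{t} + O(1)$ if $d = 3$, equals $\ln(t) + O(1)$ if $d = 4$, and is bounded if $d \ge 5$.
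\end{proof}

\end{document}
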